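\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\CAT}{\operatorname{CAT}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\sm}{\operatorname{sm}}
\newcommand{\id}{\operatorname{id}}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{prob}{Problem}[section]

\begin{document}

\title[Smooth stability under an upper curvature bound]
{Smooth stability of manifolds with\\ an upper curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Gromov--Hausdorff convergent sequences of closed Riemannian
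manifolds with an upper bound on sectional curvature and a lower bound
on injectivity radius.
We prove that the PL type of such a sequence is eventually constant in
every dimension.
The diffeomorphism type is eventually constant in dimensions at most
six, and this fails in each higher dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Limits of Riemannian manifolds with a one-sided curvature bound are
singular spaces, and the convergence gives no control of the metric
tensors in coordinates.
Nevertheless, if no collapse occurs, the limit determines the topology
of the nearby manifolds.
For upper curvature bounds, we decide whether it also determines their
PL and smooth structures.

\subsection{Motivations}

For $\kappa\in\R$ and $\iota>0$, let $\M(n,\kappa,\iota)$ be the class
of closed connected Riemannian $n$-manifolds of sectional curvature
$\le\kappa$ and injectivity radius $\ge\iota$.
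We call a sequence \emph{convergent} if it converges to a compact metric
space in the Gromov--Hausdorff topology.

Under two-sided curvature bounds, almost all members of a non-collapsing
convergent sequence are diffeomorphic, by the Cheeger--Gromov compactness
theorem.
Under a lower bound alone they are homeomorphic, by Perelman
\cite{perelman}.
Whether they are diffeomorphic is known as the Diffeomorphism Stability
Question; Pro--Wilhelm \cite{pw} answered it affirmatively in dimension
four.

Under an upper bound alone, the known results are as follows.
By Grove--Petersen--Wu \cite{gpw}, the members of $\M(n,\kappa,\iota)$ of
bounded volume have finitely many homeomorphism types if $n\ge4$, and
finitely many diffeomorphism types if $n\ge5$.
Lytchak--Nagano \cite[Theorem 1.3]{ln2} proved that the limit of a
convergent sequence in $\M(n,\kappa,\iota)$ is a topological manifold
homeomorphic to almost all members.
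This leaves the Diffeomorphism Stability Question for upper bounds:

\begin{prob}\label{prob}
Let $(M_i)$ be a convergent sequence in $\M(n,\kappa,\iota)$.
Are $M_i$ and $M_j$ diffeomorphic, or at least PL homeomorphic, for all
large $i,j$?
\end{prob}

For $n\le3$ the answer is affirmative by \cite{ln2} and the uniqueness of
smooth structures.
To our knowledge, the problem has been open for $n\ge4$.
We solve it in all dimensions.

\subsection{Stability}

Our main result is the following.

\begin{thm}\label{thm: main}
Let $(M_i)$ be a convergent sequence in $\M(n,\kappa,\iota)$.
Then $M_i$ and $M_j$ are PL homeomorphic for all large $i,j$.
If $n\le6$, then they are diffeomorphic.
\end{thm}

No orientability is assumed.
The restriction on $n$ is sharp, as we show by adapting the warping
construction of Farrell--Jones \cite{fj}.

\begin{thm}\label{thm: counter}
For every $n\ge7$ there exist $\kappa,\iota$ and a convergent sequence in
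$\M(n,\kappa,\iota)$ that alternates between two non-diffeomorphic
manifolds.
\end{thm}

\subsection{Applications}

Theorem \ref{thm: main} has a uniform version.

\begin{cor}\label{cor: uniform}
Given $n,\kappa,\iota$ and $v>0$, there exists $\epsilon>0$ such that any
two members of $\M(n,\kappa,\iota)$ of volume $\le v$ at
Gromov--Hausdorff distance $<\epsilon$ are PL homeomorphic, and are
diffeomorphic if $n\le6$.
\end{cor}

In particular, the finiteness of diffeomorphism types mentioned above
extends to $n=4$.

\subsection{Sketch of the proof}

A related argument appears in Nagano's study of walls
\cite[Sections 8 and 9]{nagano}.
He considers strainer maps of corank one.
Their fibers are uniformly locally contractible and of dimension one, so
they are trees, and he assembles these trees into a product.
We use a similar mechanism in corank two and three, where uniform local
contractibility still determines manifold fibers up to small
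homeomorphisms.
In these dimensions a homeomorphism carries all the information of a
diffeomorphism.

\emph{Step} 1.
We prove that compact regular fibers of dimension two and three are
topologically stable, also in families.
The induction on the dimension of fibers follows the pattern of
\cite{perelman} and \cite{ln2}.

\emph{Step} 2.
Let $n=4$.
The distance function from a finite net has finitely many critical points
on the limit space; compare the Morse theory of min-type functions in
\cite{gr}.
We cross each critical level by attaching star-shaped $4$-balls.
All gluing then takes place along $3$-manifolds controlled by Step 1.

\emph{Step} 3.
Let $n\ge5$.
The obstruction to PL stability lies in the third cohomology modulo two.
We construct a continuous field of strainer maps of corank three along a
cycle detecting any given class.
Here we use a hierarchy of thresholds and a rank-raising lemma modelled on
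\cite[Lemmas 4.8 and 7.5]{nagano}.
Step 1 and the Smale conjecture then show that the obstruction vanishes on
this cycle.

\subsection{Outline}

Section 2 fixes the setting and lists the topological results that we
quote.
Sections 3 and 4 concern regular maps and their fibers.
Section 5 treats dimension four.
Section 6 constructs fields of strainer maps, and Section 7 completes the
proofs of Theorem \ref{thm: main} and Corollary \ref{cor: uniform}.
Section 8 contains the proof of Theorem \ref{thm: counter}.

\section{Preliminaries}

\subsection{Convergent sequences}

We write $d_p$ for the distance function from $p$, and $U_r(p)$, $B_r(p)$
for the open and closed balls.
From here to Section 7, we fix a sequence $(M_i)$ in $\M(n,\kappa,\iota)$
converging to $X$.
After rescaling, $\kappa=1$ and $\iota=\pi$.
Then $M_i$ and $X$ are compact, geodesically complete $\CAT(1)$ spaces.
The function $d_p$ is convex on $U_{\pi/2}(p)$, the function $d_p^2$ is
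strictly convex on $B_1(p)$, and angles are upper semi-continuous under
the convergence; see \cite{bh,ln1}.

We embed all these spaces into one compact metric space in which
$M_i\to X$ in the Hausdorff sense.
For each $p\in X$ we fix points $p_i\in M_i$ with $p_i\to p$.
A sequence of maps between subsets of a metric space is called
\emph{small} if the supremum of the displacement tends to zero.
We freely discard finitely many indices.

We use two structure theorems of Lytchak--Nagano.
The space $X$ is a closed topological $n$-manifold
\cite[Theorem 1.3]{ln2}.
The set of points $x$ for which the tangent space $T_xX$ has no isometric
factor $\R^{m+1}$ is a countable union of bi-Lipschitz copies of compact
subsets of $\R^m$ \cite[Theorem 1.6]{ln1}; hence it has topological
dimension at most $m$.

\subsection{Topological results}

Smooth manifolds, possibly with corners, carry their Whitehead PL
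structures.
Diffeomorphisms, and non-degenerate piecewise smooth homeomorphisms, are
isotopic to PL homeomorphisms.

\smallskip
(T1)
Let $L_i$ be uniformly locally contractible closed $m$-manifolds in a
compact metric space, converging to a finite-dimensional compact set $L$.
If $m=2$, then $L$ is a closed surface (\cite[Theorem 2.1]{gpw} and
Moore's theorem).
If $L$ is a closed $m$-manifold, then there are small homeomorphisms
$L_i\to L$.
This combines \cite{petersen} with the $\alpha$-approximation theorem
\cite{cf,fw,jak} and, for $m=3$, the Poincar\'e conjecture; see
\cite[Section 4]{ln2}.

\smallskip
(T2) (\cite{ek})
The homeomorphism group of a compact manifold is locally contractible.
Let $C\subset V\subset L$, where $L$ is a closed manifold, $V$ is open and
$C$ is compact.
If $\lambda_i\colon V\to L$ are small open embeddings, then they agree on
$C$ with small homeomorphisms of $L$ isotopic to the identity.

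\smallskip
(T3) (\cite{dh} with (T2))
Consider a continuous map between compact metric spaces whose base is
finite-dimensional and whose fibers are compact manifolds.
Assume that for every fiber and every $\epsilon>0$, all fibers over nearby
points are homeomorphic to it by maps of displacement $<\epsilon$.
Then the map is a fiber bundle.

\smallskip
(T4) (\cite{hamilton,cerf1,hatcher})
For compact manifolds of dimension $\le3$, a homeomorphism that is PL on
the boundary is isotopic to a PL homeomorphism relative to the boundary,
and isotopic PL homeomorphisms are PL isotopic.
The inclusion of the diffeomorphism group into the homeomorphism group is
a weak homotopy equivalence.

\smallskip
(T5) (\cite[Essays I and IV]{ks})
Two PL structures $\alpha,\alpha'$ on a manifold $L$ without boundary of
dimension $\ge5$ have a difference class
$\Delta(\alpha,\alpha')\in H^3(L;\Z/2)$.
It vanishes if and only if they are isotopic.
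It is additive, and natural under restrictions to open sets and products
with PL manifolds.

\smallskip
(T6) (\cite{hm,cerf2})
PL homeomorphic closed smooth manifolds of dimension $\le6$ are
diffeomorphic.

\smallskip
(T7) (Eilenberg--Borsuk \cite{borsuk})
Let $K$ be a separable metric space with $\dim K\le m$, let $A\subset K$
be closed, and let $\Omega$ be a non-empty $(l-1)$-connected manifold,
$l\ge0$.
Every map $A\to\Omega$ extends over $K-Y$ for some closed set
$Y\subset K-A$ with $\dim Y\le m-l-1$.

\smallskip
By (T1), we can fix small homeomorphisms $\theta_i\colon M_i\to X$.

\section{Regular maps with distance coordinates}

\subsection{Admissible functions}

Fix a smooth non-decreasing function $\chi$ with $\chi(t)=t$ for $t\le1$
that is constant for $t\ge2$.
Put $h_p:=\chi\circ d_p^2$.
An \emph{admissible function} is an expression
$u=\Psi(h_{p_1},\dots,h_{p_N})$ with $\Psi$ smooth and $p_a\in X$.
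Replacing each $p_a$ by its fixed approximation in $M_i$ gives a smooth
function $u_i$ on $M_i$, the \emph{lift} of $u$.
The lifts are uniformly Lipschitz and converge to $u$.
A map to $\R^k$ is admissible if its coordinates are.
In a \emph{smooth family}, $\Psi$ depends smoothly on a parameter.
On any compact subset of $\{0<d_p<1\}$ we may treat $d_p$ as admissible.

For $x\in X$, let $\Lambda_x(u)$ be the set of all accumulation values of
$|du_i(y_i)|$, for all sequences $y_i\in M_i$ with $y_i\to x$.
This set is non-empty and compact.
By a diagonal argument, it is upper semi-continuous in $x$, jointly with
the parameter of a smooth family.

\begin{defn}
An admissible map $F\colon X\to\R^k$ is \emph{regular at $x$} if
$0\notin\Lambda_x(\mu\cdot F)$ for every unit vector $\mu\in\R^k$.
\end{defn}

Regularity is an open condition.
If $F$ is regular on a compact set, then there is $c>0$ with
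$|d(\mu\cdot F_i)|\ge c|\mu|$ on a fixed neighborhood of this set, for all
$\mu$ and all large $i$.
The same holds uniformly in compact families.

\subsection{Raising the rank}

Given $x\in X$, let $\partial_r$ denote differentiation along the geodesics
of $M_i$ issuing from $x_i$.
The next two lemmas are variants of
\cite[Propositions 7.3 and 9.4]{ln1}.

\begin{lem}\label{lem: radial}
Let $u$ be admissible, $x\in X$ and $\epsilon>0$.
There is $r>0$ such that, if $0<d(x,y)\le r$ and $y_i\to y$, then
\[
\limsup_{i\to\infty}
\left|\partial_ru_i(y_i)-\frac{u(y)-u(x)}{d(x,y)}\right|\le\epsilon.
\]
\end{lem}

\begin{proof}
By the chain rule it suffices to treat $d_p$ with $0<d(p,x)<\pi/2$; the
case $p=x$ is trivial.
For a geodesic $\gamma\colon[0,1]\to X$ from $x$, the quotient
$(d_p(\gamma(t))-d_p(x))/t$ decreases to $-\cos\angle_x(p,\gamma(1))$ as
$t\downarrow0$.
This limit is continuous on the compact set of all such $\gamma$.
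By Dini's theorem, the convergence is uniform in $\gamma$.

Put $t:=d(x,y)$, and extend the geodesic $x_iy_i$ to length one.
By convexity, the derivative of $d_{p_i}$ at $y_i$ lies between its
difference quotients on $[0,t_i]$ and on $[t_i,2t_i]$, where
$t_i=d(x_i,y_i)$.
Along a subsequence the geodesics converge to some $\gamma$ with
$\gamma(t)=y$.
For small $t$, both limit quotients are uniformly close to
$-\cos\angle_x(p,\gamma(1))$, and the first is $(d_p(y)-d_p(x))/t$.
\end{proof}

\begin{lem}\label{lem: raise}
If $F$ is regular at $x$, then there is $r>0$ such that $(F,d_x)$ is
regular at every $y$ with $F(y)=F(x)$ and $0<d(x,y)\le r$.
\end{lem}

\begin{proof}
Near $x$ we have $|d(\mu\cdot F_i)|\ge c|\mu|$.
By Lemma \ref{lem: radial}, we may assume
$\limsup|\partial_rF_i(y_i)|\le c/2$.
Suppose that the differential of $\mu\cdot F_i+\mu_0d_{x_i}$ at $y_i$ tends
to zero along a subsequence.
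Then $c|\mu|\le|\mu_0|$.
Evaluation on $\partial_r$ gives $|\mu_0|\le c|\mu|/2$.
Hence $\mu=0$ and $\mu_0=0$.
\end{proof}

\subsection{Local contractibility}

\begin{lem}\label{lem: lgc}
Let $F$ be regular on a compact set $K\subset F^{-1}(0)$.
Then every point of $K$ is a limit of points of $F_i^{-1}(0)$.
There are $C,s_0>0$ such that, for large $i$, every ball in $F_i^{-1}(0)$
of radius $s<s_0$ centered within $s_0$ of $K$ is contractible in the
concentric ball of radius $Cs$ in $F_i^{-1}(0)$.
\end{lem}

\begin{proof}
For $y\in M_i$ near $K$, lift the segment from $F_i(y)$ to $0$ to a curve
from $y$ orthogonal to the fibers of $F_i$.
Its length is at most $|F_i(y)|/c$.
Taking the end point gives a continuous retraction onto $F_i^{-1}(0)$ near
$K$.
This proves the first claim.
For the second, contract along geodesics in $M_i$ and apply the retraction.
\end{proof}

\section{Fibers of dimension two and three}

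\begin{defn}
A \emph{regular system of dimension $m$} consists of admissible maps
$F\colon X\to\R^{n-m}$ and $G\colon X\to\R$ such that $F$ is regular on
$P:=\{F=0,\,G\le0\}$ and $(F,G)$ is regular on $\partial P:=\{F=0,\,G=0\}$.
It is \emph{closed} if $G=-1$.
\end{defn}

The lifts define compact smooth $m$-manifolds $P_i$ with boundary
$\partial P_i$.
For a smooth family of regular systems over a compact smooth manifold $\B$,
possibly with boundary, put $E:=\{(b,y)\mid y\in P_b\}\subset\B\times X$.
Define $E_i\subset\B\times M_i$ in the same way.
For large $i$, the projection $E_i\to\B$ is a smooth fiber bundle.

\begin{prop}\label{prop: fibers}
Assume that the systems are closed of dimension two, or are of dimension
three.
Then the following hold:
\begin{enumerate}
\item
each $P_b$ is a compact topological manifold with boundary $\partial P_b$,
and $E\to\B$ is a fiber bundle;
\item
there are small homeomorphisms $E_i\to E$ commuting with the projections
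to $\B$;
\item
if $\B$ is a point, then they can be chosen to extend any given small
homeomorphisms $\partial P_i\to\partial P$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step} 1.
We show that, in either dimension, the case of a single system implies (1)
and (2) for families.
Along a short path $b(s)$ in $\B$ we can find vector fields on $M_i$, of
norm bounded independently of $i$, whose flow carries $P_{b(0),i}$ to
$P_{b(s),i}$.
Indeed, we solve $dF_i(V)=-\partial_sF_i$, together with
$dG_i(V)=-\partial_sG_i$ near the boundary, and patch by a partition of
unity.
Thus $P_{b,i}$ and $P_{b',i}$ are diffeomorphic by a map of displacement at
most $Cd(b,b')$.

Let $T:=\{0\}\cup\{1/i\}$.
Map $E\sqcup\bigsqcup_iE_i$ to $\B\times T$, sending $E$ to $\B\times\{0\}$
and $E_i$ to $\B\times\{1/i\}$.
The diffeomorphisms just constructed and the small homeomorphisms
$P_{b,i}\to P_b$ verify the hypothesis of (T3).
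So this map is a fiber bundle, and (1) follows.
Consider the associated bundle whose fiber over $(b,t)$ consists of the
homeomorphisms from the fiber over $(b,t)$ to $P_b$.
Its fibers are locally contractible and its base is finite-dimensional.
Hence the identity section over $\B\times\{0\}$ extends to a neighborhood.
This gives (2).

\emph{Step} 2.
For a closed system of dimension two, Lemma \ref{lem: lgc} and (T1) apply.
By Step 1, the proposition holds for families of such systems.

\emph{Step} 3.
Let $(F,G)$ have dimension three.
We prove that $P$ is a manifold.
By Step 2, the function $G$ on $P$ is a bundle of closed surfaces over some
interval $[-\eta,0]$.
So $\partial P$ is a closed surface with a collar in $P$.

Let $x\in P-\partial P$.
Take $r$ as in Lemma \ref{lem: raise}, so small that $G<0$ on $B_r(x)$.
By Step 2, $d_x$ is a bundle map from $P\cap B_r(x)-\{x\}$ to $(0,r]$ whose
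fiber is a closed surface $S$.
Hence $P\cap B_r(x)$ is the cone over $S$.
Fix $s>0$ much smaller than $r$, and put $C_i:=P_i\cap B_s(x_i)$.
For large $i$, this is a non-empty compact $3$-manifold whose boundary is
homeomorphic to $S$.
Its inclusion into $P_i\cap B_r(x_i)$ is a homotopy equivalence, since
$(F,d_x)$ is regular in between.
It is also null-homotopic, by Lemma \ref{lem: lgc}.
Thus $C_i$ is contractible, and $S$ is a $2$-sphere.

\emph{Step} 4.
We realize the double of $P$ as
\[
\hat P:=\{(y,s)\in X\times\R\mid F(y)=0,\ G(y)+s^2=0\},
\]
and define $\hat P_i$ similarly.
The maps $(F_i,G_i+s^2)$ on $M_i\times\R$ are uniformly submersive near
$\hat P_i$, so the proof of Lemma \ref{lem: lgc} applies to them.
By (T1) there are small homeomorphisms $\varphi_i\colon\hat P_i\to\hat P$.
By Step 2 there are small homeomorphisms $\psi_i$ between the bicollars
$\{|s|\le s_0\}$ that preserve $s$.
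Using the product structure of the bicollar in $\hat P$, we may prescribe
$\psi_i$ on $\{s=0\}$.
By (T2), $\varphi_i\psi_i^{-1}$ agrees on $\{|s|\le s_0/2\}$ with a small
homeomorphism $\lambda_i$ of $\hat P$.
Then $\lambda_i^{-1}\varphi_i$ is small and equals $\psi_i$ near $\{s=0\}$.
So it restricts to the halves $\{s\ge0\}$, which are copies of $P_i$ and
$P$.
This proves (2) and (3) for a single system, and Step 1 finishes the proof.
\end{proof}

\section{Stability in dimension four}

Throughout this section, $n=4$.

\subsection{Minima of admissible functions}

Let $g_1,\dots,g_N$ be admissible.
We call $g_a$ \emph{active} at $x$ if $g_a(x)=\min_b g_b(x)$.
We say that $\min_ag_a$ is \emph{regular at $x$} if every convex
combination of the active functions is regular at $x$.

We have the following \emph{convexity test}.
Suppose that the lifts of the active functions are convex near a geodesic
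$xz$, and that each active function is smaller at $z$ than at $x$.
Then the minimum is regular at $x$.
Indeed, for $y_i\to x$, the derivatives of these lifts at $y_i$ in the
direction of $z_i$ are bounded above by a negative constant.

For $\beta>0$, put
\[
\sm_\beta(g_1,\dots,g_N):=-\frac1\beta\log\sum_{a=1}^N e^{-\beta g_a}.
\]
This admissible function lies between $\min_a g_a-\beta^{-1}\log N$ and
$\min_a g_a$.
The differential of its lift is a convex combination of the differentials
of the lifts of $g_a$, with weights $e^{-\beta(g_a-\sm_\beta)}$.

\begin{lem}\label{lem: soft}
Let $g_1,\dots,g_N,q$ be smooth families of admissible functions over a
compact interval.
Suppose that $\min(g_1,\dots,g_N,q)$ is regular on its zero set for every
parameter.
Then the same holds for $\min(\sm_\beta(g_1,\dots,g_N),q)$ for all large
$\beta$.
\end{lem}

\begin{proof}
As $\beta\to\infty$, the zeros of the second function accumulate only at
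zeros of the first.
Near such a zero $x$, and for nearby parameters, the differentials of the
convex combinations of the lifts active at $x$ have norm at least some
$c>0$.
The functions not active at $x$ enter with total weight tending uniformly
to zero.
Compactness gives the claim.
\end{proof}

Taking $q=1$ gives the corresponding statement for $\sm_\beta$ itself.

\subsection{Stable domains}

We call $W=\{\min(f,q)\le0\}$ a \emph{domain} if $f,q$ are admissible,
$\min(f,q)$ is regular on its zero set $L$, and $(f,q)$ is regular on
$\{f=q=0\}$.
The case $q=1$ is allowed.
The lifts define compact $4$-manifolds $W_i$, possibly with corners.
Apply Proposition \ref{prop: fibers} to $\{f=q=0\}$, and then to
$\{f=0,\,q\ge0\}$ and $\{q=0,\,f\ge0\}$.
We see that $L$ is a closed $3$-manifold, and that there are small
homeomorphisms $\vartheta_i\colon\partial W_i\to L$.

\begin{defn}
The domain $W$ is \emph{stable} if, for all large $i,j$, there is a PL
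homeomorphism $W_i\to W_j$ whose restriction to the boundary is isotopic to
$\vartheta_j^{-1}\vartheta_i$.
\end{defn}

By (T2), this does not depend on the choice of $\vartheta_i$.
Let $W,W'$ be domains, and let $\tau_i\colon W_i\to W_i'$ be PL
homeomorphisms.
If the maps
\begin{equation}\label{eqn: transport}
\vartheta_i'\circ\tau_i\circ\vartheta_i^{-1}\colon L\to L'
\end{equation}
are mutually isotopic for large $i$, then $W$ is stable if and only if $W'$
is stable.

\begin{lem}\label{lem: family}
Let $f^s$, $s\in[0,1]$, be a smooth family of admissible functions, each
regular on its zero set.
If $\{f^0\le0\}$ is stable, then so is $\{f^1\le0\}$.
\end{lem}

\begin{proof}
Choose smooth isotopies $\tau_i^s$ of $M_i$ carrying $\{f_i^0\le0\}$ to
$\{f_i^s\le0\}$.
By Proposition \ref{prop: fibers}, the zero sets $L^s$ form a trivial
bundle over $[0,1]$, and the maps $\vartheta_i^s$ can be chosen
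continuously in $s$.
In a fixed trivialization,
$\vartheta_i^s\tau_i^s(\vartheta_i^0)^{-1}$ is an isotopy of $L^0$ starting
at the identity.
So the maps \eqref{eqn: transport} are mutually isotopic.
\end{proof}

\begin{lem}\label{lem: round}
Let $W=\{\min(f,q)\le0\}$ be a domain.
For all large $\beta$, the set $W'=\{\sm_\beta(f,q)\le0\}$ is a domain, and
it is stable if and only if $W$ is stable.
\end{lem}

\begin{proof}
It is a domain by Lemma \ref{lem: soft}.
By regularity and a partition of unity, there are $c,\eta>0$ and smooth
vector fields $V_i$ on $M_i$ of norm $\le1$ with the following property.
On $\{|\min(f_i,q_i)|\le\eta\}$, each of $f_i,q_i$ has derivative $\ge c$
along $V_i$ wherever its value is $\le2\eta$.
For large $\beta$, the derivative of $\sm_\beta(f_i,q_i)$ along $V_i$ is
then $\ge c/2$ on that set.
So $W_i'$ is obtained from $W_i$ by adding a collar made of flow lines of
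length $\le C/\beta$, with $C$ independent of $i$ and $\beta$.

This gives PL homeomorphisms $\tau_i\colon W_i\to W_i'$ moving boundary
points by at most $2C/\beta$.
Two of the maps \eqref{eqn: transport} differ by a homeomorphism of $L$ of
displacement at most $4C/\beta+o(1)$.
Since $L$ does not depend on $\beta$, (T2) shows that they are isotopic if
$\beta$ is large.
\end{proof}

\begin{lem}\label{lem: ball}
Let $W=\{f\le0\}$ and $W'=\{\min(f,q)\le0\}$ be domains.
Suppose that $D_i:=\{f_i\ge0,\,q_i\le0\}$ is a finite disjoint union of PL
$4$-balls for large $i$.
If $W$ is stable, then so is $W'$.
\end{lem}

\begin{proof}
Consider
\[
A:=\{f=0,\,q\le0\},\quad A':=\{q=0,\,f\ge0\},\quad A'':=\{f=0,\,q\ge0\}.
\]
These have the common boundary $\{f=q=0\}$.
For the lifted sets we have $\partial W_i=A_i\cup A_i''$,
$\partial D_i=A_i\cup A_i'$ and $\partial W_i'=A_i'\cup A_i''$.
By Proposition \ref{prop: fibers} there are small homeomorphisms
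$\vartheta_i$ from $A_i\cup A_i'\cup A_i''$ to $A\cup A'\cup A''$ preserving
the three pieces.
Apply (T4) first to the common boundary and then to each piece.
Thus $\vartheta_j^{-1}\vartheta_i$ is isotopic, through maps preserving the
pieces, to a PL homeomorphism $\psi$.

Take a PL homeomorphism $W_i\to W_j$ given by stability.
By (T4) its boundary value is PL isotopic to $\psi$.
After a change in a collar, it equals $\psi$ on $\partial W_i$.
Extend $\psi|_{\partial D_i}$ over $D_i$ by coning.
We obtain a PL homeomorphism $W_i'\to W_j'$ equal to $\psi$ on the boundary.
\end{proof}

\subsection{The distance from a net}

Put $\rho:=1/10$.
Choose a finite $\rho$-dense set $\{p_1,\dots,p_N\}$ in $X$, and write
$h_a:=h_{p_a}$ and $h:=\min_ah_a$.
Then $0\le h\le\rho^2$.
Let $S(x)$ be the set of indices active at $x$.
For a non-empty subset $S$ of some $S(x)$, the function
$h_S:=\max_{a\in S}h_a$ has a unique minimum point $c_S$, by strict
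convexity.

We call $x$ \emph{critical} if $x=c_{S(x)}$.
There are finitely many critical points.
At any other point $x$, the function $h$ is regular, by the convexity test
with $z=c_{S(x)}$.
Choose $\delta\in(0,\rho^2)$ such that the intervals
$[t_0-\delta,t_0+\delta]$ around the critical values $t_0$ are disjoint.
Write $f^\beta:=\sm_\beta(h_1,\dots,h_N)$.

\begin{lem}\label{lem: cross}
For each critical value $t_0$ there is $t_-\in(t_0-\delta,t_0)$ with the
following property for all large $\beta$:
if $\{f^\beta\le t_-\}$ is stable, then so is $\{f^\beta\le t_0+\delta\}$.
\end{lem}

\begin{proof}
\emph{Step} 1. Choice of constants.
Let $\mathcal C$ be the set of critical points with value $t_0$.
If $c\in\mathcal C$, $S\subset S(c)$ and $c_S\ne c$, then convexity gives
\begin{equation}\label{eqn: slope}
h_S\le t_0-4\epsilon d_c\quad\text{on the geodesic }cc_S
\end{equation}
for some $\epsilon>0$.
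Fix one $\epsilon$ for all such pairs.
Choose $r\in(0,\rho)$ so small that $\epsilon r<\delta$, that the balls
$B_{3r}(c)$, $c\in\mathcal C$, are disjoint, and that the following hold
for each $c\in\mathcal C$:
\begin{itemize}
\item $r<d(c,c_S)$ for the sets $S$ in \eqref{eqn: slope};
\item on $B_r(c)$ we have $h<t_0+\delta$, and $h_a>\max(h,t_0)$ for
$a\notin S(c)$;
\item Lemma \ref{lem: radial} holds at $c$ with radius $r$ and error
$\epsilon/4$ for every $h_a$.
\end{itemize}
Put $t_-:=t_0-\epsilon r$.
Using cut-off functions of the $d_c$, choose an admissible $q$ that equals
$d_c-r$ near each sphere $\{d_c=r\}$, is negative in the balls $U_r(c)$, and
is positive outside their closures.

\emph{Step} 2.
We claim that $\min(h-t,q)$ is regular on its zero set for every
$t\in[t_-,t_0+\delta]$.
Let $x$ be a zero.
If $q(x)>0$, then $x$ is not critical.
If $h(x)>t$, then only $q$ is active.
In both cases the claim holds.

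Assume $h(x)=t$ and $d(c,x)=r$ with $c\in\mathcal C$.
Then $S:=S(x)\subset S(c)$.
By the convexity test, applied to $d_c$ and the $h_a$ with $a\in S$, it
suffices to find $z\in U_r(c)$ with $h_S(z)<t$.
If $c_S=c$, take $z=c$.
Otherwise take $z\in cc_S$ at distance $r/2$ from $c$.
Then \eqref{eqn: slope} gives $h_S(z)\le t_0-2\epsilon r<t$.

By Lemma \ref{lem: soft}, for large $\beta$ the function
$\min(f^\beta-t,q)$ is regular on its zero set for all these $t$.
Also $f:=f^\beta-t_-$ is regular on its zero set, because $t_-$ is not a
critical value.

\emph{Step} 3.
Let $c\in\mathcal C$, let $y\in B_r(c)$ satisfy $f(y)=0$, and let
$y_i\to y$.
If $h_a(y)\le t_0-\epsilon r/2$, then $a\in S(c)$ and $y\neq c$.
So Lemma \ref{lem: radial} gives
$\limsup\partial_rh_{a,i}(y_i)\le-\epsilon/4$.
Every other index has weight at most $e^{-\beta\epsilon r/2}$ at $y$.
Therefore, for large $\beta$ and then large $i$,
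\begin{equation}\label{eqn: inward}
f_i(c_i)>0,\qquad
\partial_rf_i\le-\epsilon/8\quad\text{on }\{f_i=0\}\cap B_r(c_i).
\end{equation}

It follows that $(f,q)$ is regular on $\{f=q=0\}$.
Indeed, linear combinations with coefficients of equal sign are regular by
Step 2.
Those with coefficients of opposite sign are regular by
\eqref{eqn: inward} and $\partial_rq_i=1$.
So $\{\min(f,q)\le0\}$ is a domain.

By \eqref{eqn: inward}, a geodesic of length $r$ from $c_i$ meets
$\{f_i=0\}$ at most once.
Hence $\{f_i\ge0\}\cap B_r(c_i)$ is star-shaped in normal coordinates at
$c_i$, and the radial field points strictly outward along its faces.
It is therefore a PL $4$-ball.
Lemma \ref{lem: ball} shows that $\{\min(f,q)\le0\}$ is stable if
$\{f\le0\}$ is stable.

\emph{Step} 4.
For large $\beta'$, consider the family $\sm_{\beta'}(f^\beta-t,q)$ with
$t\in[t_-,t_0+\delta]$.
By Step 2 and Lemma \ref{lem: soft}, its members are regular on their zero
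sets.
Apply Lemma \ref{lem: round} at $t_-$, then Lemma \ref{lem: family}, and
then Lemma \ref{lem: round} at $t_0+\delta$.
We find that $\{\min(f^\beta-t_0-\delta,q)\le0\}$ is stable.
Since $f^\beta\le h<t_0+\delta$ on $\{q\le0\}$, this domain and its lifts
coincide with $\{f^\beta\le t_0+\delta\}$ and its lifts.
\end{proof}

\begin{prop}\label{prop: four}
If $n=4$, then $M_i$ and $M_j$ are PL homeomorphic for all large $i,j$.
\end{prop}

\begin{proof}
Apply Lemma \ref{lem: cross} to each critical value.
Then take $\beta$ so large that, in addition, $f^\beta$ is regular at all
levels in $[-1,2\rho^2]$ outside the intervals $(t_-,t_0+\delta)$.
This is possible by Lemma \ref{lem: soft}.
The domain $\{f^\beta\le-1\}$ is empty, hence stable.
Applying Lemmas \ref{lem: family} and \ref{lem: cross} alternately, we see
that $\{f^\beta\le2\rho^2\}$ is stable.
Its lifts are the manifolds $M_i$.
\end{proof}

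\section{Fields of strainer maps}

In this section, $n\ge5$ and $k:=n-3$.

\subsection{Straight maps}

We use a version of the strainer maps of \cite{ln1} that is formulated in
terms of the lifts.
For an admissible function $u$, put
\[
\osc_x(u):=\lim_{r\to0}\limsup_{i\to\infty}\ \sup_{\gamma,s,t}
\left|(u_i\circ\gamma)'(s)-(u_i\circ\gamma)'(t)\right|,
\]
where $\gamma$ runs over the unit speed geodesic segments in $U_r(x_i)$.
This is a seminorm in $u$, and is upper semi-continuous in $x$.

\begin{defn}
An admissible map $F\colon X\to\R^m$ is
\emph{$(\delta,\epsilon)$-straight at $x$} if, for every unit vector $\mu$,
\[
\osc_x(\mu\cdot F)<\delta,\qquad
\Lambda_x(\mu\cdot F)\subset(1-\epsilon,1+\epsilon).
\]
If $\epsilon=\delta$, we call $F$ an \emph{$(m,\delta)$-strainer map at $x$}.
\end{defn}

For $F$ in a finite-dimensional space of admissible maps, this is an open
condition on $(x,F)$.

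\begin{lem}\label{lem: osc}
The diameter of $\Lambda_x(u)$ is at most $2\osc_x(u)$.
\end{lem}

\begin{proof}
Let $y_i\to x$, and let $s>0$ be small.
The number $|du_i(y_i)|$ differs from the maximum of
$(u_i(z)-u_i(y_i))/s$ over the sphere $\{d(y_i,z)=s\}$ by at most the
supremum in the definition of $\osc_x$, taken with $r=2s$.
These maxima converge to the corresponding maximum in $X$, which does not
depend on $(y_i)$.
Now let $s\to0$.
\end{proof}

\begin{lem}\label{lem: split}
If $T_xX$ has an isometric factor $\R^m$, then for every $\delta>0$ there is
an $(m,\delta)$-strainer map at $x$.
\end{lem}

\begin{proof}
Let $e_1,\dots,e_m$ be an orthonormal basis of the factor.
Choose points $p_l^\pm$ at distance $1/2$ from $x$ in the directions
$\pm e_l$.
Let $y_i\to x$.
Extend the geodesic from $p^+_{l,i}$ beyond $y_i$ by length $1/2$.
Any limit of these extensions makes angle $\pi$ with $e_l$ at $x$, by upper
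semi-continuity.
So it starts in the direction $-e_l$.
By upper semi-continuity again, the gradients of the distance functions from
$p^+_{l,i}$ and $p^-_{l,i}$ at $y_i$ have sum tending to zero.

Both functions are convex, so $\osc_x(d_{p_l^+})=0$.
For $l\ne l'$, the angles at $y_i$ between $p^+_{l,i}$ and $p^\pm_{l',i}$
have upper limits $\le\pi/2$.
Since their sum tends to $\pi$, both tend to $\pi/2$.
Thus $(d_{p_1^+},\dots,d_{p_m^+})$ is the required map.
\end{proof}

\subsection{A hierarchy of thresholds}

Put
\[
\tau:=\frac1{1000(n+1)},\qquad \delta_m:=\tau^{n+2-m}\quad(k\le m\le n+1).
\]
Let $O_m$ be the open set of points at which an $(m,\delta_m)$-strainer map
exists.
Then $O_{n+1}$ is empty, since $\dim M_i=n$.
For $k-1\le m\le n$, put
\[
Z_m:=X-(O_{m+1}\cup\dots\cup O_{n+1}).
\]
These sets are closed and increasing, and $Z_n=X$.
We have $Z_m-Z_{m-1}\subset O_m-O_{m+1}$.
By Lemma \ref{lem: split} and Subsection 2.1, $\dim Z_m\le m$.

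The next lemma is the analogue of \cite[Lemma 4.8]{nagano}.

\begin{lem}\label{lem: gap}
Let $k\le m\le n$ and $x\notin O_{m+1}$.
Let $H$ be an $(m,\delta_m)$-strainer map at $x$, and let
$F\colon X\to\R^k$ be $(2\delta_m,1/4)$-straight at $x$.
Then there is a $k\times m$ matrix $T$ such that, for all unit vectors $\mu$,
\begin{equation}\label{eqn: gap}
\max\Lambda_x\bigl(\mu\cdot(F-TH)\bigr)<31\tau.
\end{equation}
\end{lem}

\begin{proof}
Pass to a subsequence along which the Gram matrices at $x_i$ of the
differentials of the coordinates of $F_i$ and $H_i$ converge.
The limit is a semi-definite inner product on the span of these coordinates.
Its norm satisfies $\|u\|\in\Lambda_x(u)$.
Let $TH$ be the orthogonal projection of $F$ to the span of $H$, and let $H'$
be an orthonormal basis of that span.
Unit combinations of $H'$ have oscillation $<2\delta_m$.
Hence $u:=\mu\cdot(F-TH)$ satisfies $\osc_x(u)\le6\delta_m$.

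Suppose $\|u\|\ge30\tau$.
Then $(H',u/\|u\|)$ is orthonormal, and its unit combinations have
oscillation at most $2\delta_m+\delta_{m+1}/5<\delta_{m+1}/3$.
By Lemma \ref{lem: osc}, it is an $(m+1,\delta_{m+1})$-strainer map at $x$.
This contradicts $x\notin O_{m+1}$.
So $\|u\|<30\tau$, and Lemma \ref{lem: osc} gives
$\max\Lambda_x(u)<30\tau+12\delta_m<31\tau$.
\end{proof}

\subsection{Extension of fields}

A \emph{$(\delta,\epsilon)$-field} on $A\subset X$ is a continuous map
$x\mapsto F^x$ from $A$ to a finite-dimensional space of admissible maps
$X\to\R^k$ such that $F^x$ is $(\delta,\epsilon)$-straight at $x$.
If $A$ is closed in an open set $U$, then such a field extends to a
neighborhood of $A$ in $U$, by Tietze's theorem and openness.

\begin{lem}\label{lem: extend}
Let $k\le m\le n$, let $0<\epsilon\le1/5$, and let $A$ be closed in an open
set $U\subset X$.
Let $K\subset Z_m-Z_{m-1}$ be a finite disjoint union of compact sets, on
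each of which a single map is an $(m,\delta_m)$-strainer map.
If $A$ carries a $(2\delta_m,\epsilon)$-field, then there is a closed subset
$Y$ of $U$ with $\dim Y\le n-4$ such that $(A\cup K)\cap(U-Y)$ carries a
$(2\delta_m,\epsilon+35\tau)$-field.
\end{lem}

\begin{proof}
Denote the locally constant choice of strainer maps on $K$ by $H$.
Extend the given field $F^x$ to a closed neighborhood $V$ of $A$ in $U$.
Condition \eqref{eqn: gap} is open in $(x,F)$ and convex in $T$.
By Lemma \ref{lem: gap} and a partition of unity, there is a continuous
matrix function $T$ on $K\cap V$ satisfying \eqref{eqn: gap} with $F=F^x$ at
every point.

The values of $T$ lie in the set $\Omega$ of $k\times m$ matrices whose $k$
singular values differ from $1$ by less than $\epsilon+33\tau$.
By polar decomposition, this open set is homotopy equivalent to the Stiefel
manifold of orthonormal $k$-frames in $\R^m$.
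So it is $(m-k-1)$-connected.
Since $\dim K\le m$, (T7) extends $T$ to a map $K\cap U-Y\to\Omega$, where
$Y\subset K-V$ is closed in $U$ and $\dim Y\le k-1$.

Choose a continuous function $\lambda\colon U\to[0,1]$ equal to $1$ on $A$
and supported in the interior of $V$.
Keep $F^x$ on $A$, and use
$\lambda(x)F^x+(1-\lambda(x))T(x)H$ on $K\cap U-Y$.
The map $T(x)H$ is $(2\delta_m,\epsilon+35\tau)$-straight at $x$.
Where $\lambda>0$, the convex combination has oscillation $<2\delta_m$, and
its norms are controlled by those of $F^x$ and \eqref{eqn: gap}.
\end{proof}

\begin{prop}\label{prop: field}
For every non-zero $\omega\in H^3(X;\Z/2)$ there is an open set $U\subset X$
with $\omega|_U\ne0$ that carries a $(1/100,1/4)$-field.
\end{prop}

\begin{proof}
If $\omega|_U\ne0$, then two operations preserve this property.
First, we may replace $U$ by a sufficiently large open set whose closure lies
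in $U$, since cycles are compact.
Second, we may remove a closed subset $Y$ of $U$ with $\dim Y\le n-4$.
Indeed, Alexander duality gives
$H_3(U,U-Y;\Z/2)\cong\check H_c^{n-3}(Y;\Z/2)=0$.

Start with $U:=X-Z_{k-1}$ and the empty field on $Z_{k-1}\cap U$, with
$\epsilon=\tau$.
Suppose that $Z_{m-1}\cap U$ carries a $(2\delta_m,\epsilon)$-field, where
$k\le m\le n$.
After the first operation, we may assume that the field is defined on a
compact neighborhood $A$ of $Z_{m-1}\cap\overline U$.
The part of $Z_m\cap\overline U$ outside the interior of $A$ is a compact
subset of $Z_m-Z_{m-1}$.
As $\dim X=n$, it is the union of $n+1$ compact sets, each a finite disjoint
union of compact sets of arbitrarily small diameter.
So each of these sets can serve as $K$ in Lemma \ref{lem: extend}.
Apply that lemma $n+1$ times, followed each time by the second operation.
We obtain a smaller $U$ and a $(2\delta_m,\epsilon+35(n+1)\tau)$-field on
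$Z_m\cap U$.

There are four values of $m$, and $\tau+140(n+1)\tau<1/5$.
At the end we have a $(2\tau^2,1/5)$-field on $Z_n\cap U=U$.
\end{proof}

\section{Stability in higher dimensions}

\subsection{Vanishing of the difference class}

Let $n\ge5$.
The homeomorphism $\theta_i$ transports the PL structure of $M_i$ to a PL
structure on $X$.
Let $\Delta_{ij}\in H^3(X;\Z/2)$ be the difference class of the $i$-th and
the $j$-th structures.

\begin{prop}\label{prop: ks}
We have $\Delta_{ij}=0$ for all large $i,j$.
\end{prop}

\begin{proof}
The group $H^3(X;\Z/2)$ is finite.
So it suffices to fix $\omega\ne0$ and to show $\Delta_{ij}\ne\omega$ for
all large $i,j$.
Take $U$ as in Proposition \ref{prop: field}.
By Thom's theorem \cite{thom}, there are a closed smooth $3$-manifold $\B$
and a continuous map $g\colon\B\to U$ with $g^*\omega\ne0$.
We shall prove $g^*\Delta_{ij}=0$.

\emph{Step} 1. A family of regular systems.
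By compactness there is $r\in(0,1/3)$ with the following property, for every
$b\in\B$, every unit vector $\mu$ and all large $i$.
On the ball of radius $2r$ around $g(b)_i$, the lift of $\mu\cdot F^{g(b)}$
has differential of norm $\ge3/4$, and its derivative varies by at most
$1/100$ along any geodesic segment.
The inequalities defining straightness are strict, so we can keep these
bounds under a small change of the field.
Put $\eta:=r/100$.
Subtracting constants and approximating, we obtain a smooth family $F_b$ with
these bounds and with $|F_b(g(b))|<\eta$.

Choose a smooth partition of unity $(\phi_a)$ on $\B$ and points $q_a\in X$
such that $d(q_a,g(b))<\eta$ whenever $\phi_a(b)>0$.
Let $\psi$ be a smooth non-decreasing function, constant near $0$ and on
$[3r,\infty)$, with $\psi(s)=s$ on $[r/2,2r]$.
Put
\[
G_b:=\sum_a\phi_a(b)\,\psi(d_{q_a})-r.
\]

We claim that $(F_b-t,G_b)$ is a regular system of dimension three for
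$|t|\le\eta$.
Write $x=g(b)$.
The set $\{G_b\le0\}$ lies in $B_{r+\eta}(x)$, where $F_b$ is regular.
Let $F_b(y)=t$ and $G_b(y)=0$, and let $y_i\to y$.
Then $|d(x,y)-r|\le\eta$ and $|F_b(y)-F_b(x)|\le2\eta$.
Hence $|\partial_rF_{b,i}(y_i)|\le0.04$ for large $i$.
Convexity of $d_{q_a}$ gives $\partial_rG_{b,i}(y_i)\ge0.97$, and we have
$|dG_{b,i}(y_i)|\le1$.
So the differential of $\mu\cdot F_{b,i}+\mu_0G_{b,i}$ at $y_i$ has norm at
least
\[
\max\bigl\{\,0.97|\mu_0|-0.04|\mu|,\ 0.75|\mu|-|\mu_0|\,\bigr\}.
\]
This is positive for $(\mu,\mu_0)\ne0$, which proves the claim.

\emph{Step} 2. Comparison along the fibers.
Let $D\subset\R^k$ be the closed ball of radius $\eta$.
The total space of this family over $\B\times D$ is
\[
E=\{(b,y)\in\B\times X\mid |F_b(y)|\le\eta,\ G_b(y)\le0\},
\]
with projection $(b,y)\mapsto(b,F_b(y))$.
Proposition \ref{prop: fibers} provides small homeomorphisms
$\varphi_i\colon E_i\to E$ over $\B\times D$.
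The map $\varphi_j^{-1}\varphi_i$ is a fiberwise homeomorphism between smooth
bundles of compact $3$-manifolds.
By (T4) it is fiberwise isotopic to a continuous family of diffeomorphisms,
and hence, by approximation, to a diffeomorphism $E_i\to E_j$.

Let $O\subset E$ be defined by the strict inequalities.
It is open in $\B\times X$, and contains the graph $\Gamma$ of $g$.
Let $\alpha_i'$ be the PL structure on $O$ transported by $\varphi_i$.
We have shown that $\Delta(\alpha_i',\alpha_j')=0$.

\emph{Step} 3. Comparison with the product structures.
Let $\alpha_i$ be the PL structure on $\B\times X$ transported by
$\id\times\theta_i$.
Then $\alpha_i'$ is the pull-back of $\alpha_i$ under the open embedding
\[
\lambda_i:=(\id\times\theta_i)\circ\varphi_i^{-1}\colon O\to\B\times X.
\]
These embeddings are small.
By (T2), on a fixed neighborhood of $\Gamma$ they agree with homeomorphisms
of $\B\times X$ isotopic to the identity.
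So $\Delta(\alpha_i,\alpha_i')$ vanishes there for large $i$.
By Step 2 and additivity, $\Delta(\alpha_i,\alpha_j)$ vanishes near $\Gamma$.
This class is the pull-back of $\Delta_{ij}$ under the projection to $X$.
Restricting it to $\Gamma$ gives $g^*\Delta_{ij}=0$.
\end{proof}

\subsection{Proofs of the stability theorems}

\begin{proof}[Proof of Theorem \ref{thm: main}]
For $n\le3$, the homeomorphisms $\theta_j^{-1}\theta_i$ and (T4) give PL
homeomorphisms.
For $n=4$ we use Proposition \ref{prop: four}.
For $n\ge5$ we use Proposition \ref{prop: ks} and (T5).
The assertion for $n\le6$ follows from (T6).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: uniform}]
G\"unther's comparison bounds the volumes of small balls from below.
Hence the members of $\M(n,\kappa,\iota)$ of volume $\le v$ form a precompact
class.
If no $\epsilon$ existed, then a sequence of offending pairs would
subconverge to a common limit.
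Interlacing the pairs would contradict Theorem \ref{thm: main}.
\end{proof}

\section{Instability in dimensions at least seven}

\subsection{Two smoothings of a cone}

Let $g_0$ be the unit round metric on $\Sph^6$.
Choose a diffeomorphism $f$ of $\Sph^6$ such that $\Sigma:=D^7\cup_fD^7$ is
not diffeomorphic to $\Sph^7$ \cite{milnor1}.
Let $(g_s)$ be a smooth path of metrics with $g_s=g_0$ for $s\le1$ and
$g_s=f^*g_0$ for $s\ge2$.
For $T>0$, choose a smooth convex function $w$ with $w(r)=\sinh r$ on
$[0,3T]$ that is affine on $[4T,\infty)$.
Denote its final slope by $R$.
On $\R^7$, in polar coordinates, consider
\[
\mathbf g:=dr^2+w(r)^2g_0,\qquad \mathbf g':=dr^2+w(r)^2g_{r/T}.
\]

\begin{lem}[cf.\ \cite{fj}]\label{lem: fj}
For large $T$, both metrics are complete and non-positively curved.
\end{lem}

\begin{proof}
Completeness is clear.
Where the metric on $\Sph^6$ is round and independent of $r$, the sectional
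curvatures lie between $-w''/w$ and $(1-w'^2)/w^2$.
Both are non-positive.
Near a point with $r=r_1\in[T,2T]$, use $t=r-r_1$ and magnify coordinates on
$\Sph^6$ by $e^{r_1}/2$.
As $T\to\infty$, the metric $\mathbf g'$ becomes uniformly $C^2$-close to
$dt^2+e^{2t}g_{\rm flat}$, where $g_{\rm flat}$ has constant coefficients.
The latter has curvature $-1$.
\end{proof}

\subsection{Construction of the sequence}

\begin{proof}[Proof of Theorem \ref{thm: counter}]
Fix $T$ as in Lemma \ref{lem: fj}.
Let $X$ be a $7$-sphere with a metric that is smooth except at one point $o$,
and equals $dr^2+R^2r^2g_0$ on $B_1(o)$.
The ends $\{r\ge4T\}$ of $\epsilon^2\mathbf g$ and $\epsilon^2\mathbf g'$ are
both isometric to the part $\{r\ge c\epsilon\}$ of this cone, where $c$ is a
constant.
On the $\Sph^6$ factor, the first isometry is the identity and the second is
$f$.

Replace $U_{c\epsilon}(o)$ by the disc $\{r<4T\}$ with one of these two
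metrics.
We obtain smooth metrics on $\Sph^7$ and on $\Sigma$.
The inserted discs have diameter $O(\epsilon)$, so both families converge to
$X$ as $\epsilon\to0$.

For small $\epsilon$, the metrics do not depend on $\epsilon$ outside
$U_{1/4}(o)$.
The part inside the sphere $\{d_o=1\}$ is isometric to a subset of a Hadamard
manifold.
So the curvatures are uniformly bounded above.
A short closed geodesic would lie in one of these two regions, and hence the
lengths of closed geodesics are uniformly bounded below.
Klingenberg's lemma gives a uniform lower bound on the injectivity radius.

Now take products with a fixed flat torus $\mathbb T^l$, where $l=n-7$, and
alternate between the two families as $\epsilon\to0$.
It remains to see that $\Sigma\times\mathbb T^l$ is not diffeomorphic to
$\Sph^7\times\mathbb T^l$.
Suppose that there is a diffeomorphism and that $l\ge1$.
Composing with a linear automorphism of the torus, we may assume that it
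induces the identity on $\pi_1=\Z^l$.
It lifts to a diffeomorphism from $\Sigma\times\mathbb T^{l-1}\times\R$ to
$\Sph^7\times\mathbb T^{l-1}\times\R$.
Thus $\Sigma\times\mathbb T^{l-1}$ and $\Sph^7\times\mathbb T^{l-1}$ are
$h$-cobordant.
The Whitehead group of $\Z^{l-1}$ vanishes, so they are diffeomorphic by the
$s$-cobordism theorem; see \cite{milnor2}.
By induction $\Sigma$ is diffeomorphic to $\Sph^7$, a contradiction.
\end{proof}

\end{document}
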